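\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\Div}{div}

\title[Noise prevents concentration]{Noise prevents concentration: continuity equations with random velocity on Riemannian manifolds, and the compressible Euler system}
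\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the continuity equation on a closed Riemannian manifold of dimension $d\ge2$, perturbed by Kraichnan transport noise of spatial regularity $\alpha<1/2$. The velocity is an arbitrary adapted process in $L^q_tL^p_x$, with $(2-2\alpha)/q+d/p<1-2\alpha$. Nothing is assumed about its derivatives, its divergence, or its dependence on the past of the noise. We prove that bounded data have a unique solution, which is almost surely bounded in space and time, and that this fails when the inequality is reversed. The proof rests on a maximal $L^\infty$ inequality for the inviscid equation with an adapted source in divergence form. It follows that the same noise makes every system of conservation laws with locally Lipschitz flux well posed in $L^\infty$. In particular, the compressible Euler equations on the torus have a unique local solution for all bounded data away from vacuum, with no entropy condition, and this solution is global with high probability when the noise is strong.
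\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and main results}

The density $\rho$ of a fluid moving with velocity $u$ obeys the continuity equation
$$
\partial_t\rho+\Div(\rho u)=0 .
$$
By the work of DiPerna and Lions \cite{DL} and Ambrosio \cite{Am}, this equation is well posed if $u$ has one weak derivative and bounded divergence. When the divergence is unbounded, mass can concentrate, and a bounded density may become unbounded or singular.

Transport noise can counteract this. On $\R^d$, a Brownian translation restores well-posedness of linear transport and continuity equations for H\"older velocities \cite{FGP}, and for velocities in the class $L^q_tL^p_x$, $2/q+d/p<1$, of Krylov and R\"ockner \cite{KR}; see \cite{FF,BFGM}. On a closed manifold, Galimberti and Karlsen \cite{GK} constructed a noise from finitely many smooth vector fields that rules out concentration in the mean square sense. They assume $u\in L^\infty_{t,x}\cap L^1_tW^{1,2}_x$ and $\Div u\in L^p_{t,x}$ with $p>d+2$.

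In these results the velocity does not depend on the noise, and this is essential. A smooth noise generates a flow of diffeomorphisms, and pushing a bad velocity forward by that flow reproduces the deterministic pathology; see \cite[Section 6.2]{FGP}. But in a fluid model the velocity is itself an unknown, and so it does depend on the noise. The hope behind \cite{FGP,GK}, that noise might make the equations of fluid dynamics well posed, therefore calls for a theory in which $u$ is any adapted process of a given size.

Spatially rough noise, as in Kraichnan's model \cite{Kr,LR}, does not generate a flow of maps. Coghi and Maurelli \cite{CM} discovered that it has a smoothing effect strong enough to give uniqueness for the two-dimensional Euler equations with unbounded vorticity. This anomalous regularization was established for passive scalars on $\R^d$ in \cite{GGM,DGP} and on the torus in \cite{Ro}. It was applied to active scalars in \cite{BGM,BG,GLP,LT}, and to transport with a deterministic drift in \cite{CLP}. The basic estimates of this theory are in mean square. For an incompressible active scalar, the remaining information comes from the a priori control of $L^p$ norms. A compressible flow has no such control, and its flux is only meaningful, or only Lipschitz, as long as the solution stays bounded and away from vacuum. What is needed there is a pathwise $L^\infty$ estimate. The purpose of this paper is to prove one, in the optimal range of exponents.

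Let $(M,h)$ be a closed, connected, oriented Riemannian manifold of dimension $d\ge2$. Let $e_k$ be an $L^2$ orthonormal basis of the coexact (hence divergence-free) vector fields, made of eigenfields of the Hodge Laplacian with eigenvalues $\lambda_k>0$. For $\alpha\in(0,1)$ put
$$
a_k=\lambda_k^{-d/4-\alpha/2}e_k .
$$
With independent Brownian motions $W^k$, the field $\sum_ka_kW^k$ is the incompressible Kraichnan noise of spatial regularity $\alpha$. On a flat torus it is the usual one. For an intensity $\nu>0$ we consider
\begin{equation}\label{eq:cont}
d\rho+\Div(\rho u)\,dt+\sqrt\nu\sum_k\Div(\rho a_k)\circ dW^k=0,
\end{equation}
and, more generally, systems for an unknown $U$ with values in an open convex set $\cO\subset\R^J$:
\begin{equation}\label{eq:sys}
dU+\Div F(t,U)\,dt+\sqrt\nu\sum_k\Div(Ua_k)\circ dW^k=0 .
\end{equation}
The exponents $p,q\in[2,\infty)$ will satisfy
\begin{equation}\label{eq:LPS}
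\frac{2-2\alpha}{q}+\frac dp<1-2\alpha ,
\end{equation}
which forces $\alpha<1/2$.

The flux may be random and nonlocal. It sends a function $U$ with values in a compact subset of $\cO$ to a $J$-tuple $F(t,U)$ of $L^p$ vector fields, and it sends progressively measurable processes to progressively measurable processes. We assume that for each compact $K\subset\cO$ there is a progressively measurable $g_K\ge0$, almost surely in $L^q_{\rm loc}([0,\infty))$, such that
\begin{equation}\label{eq:flux}
\norm{F(t,U)}_p\le g_K(t),\qquad \norm{F(t,U)-F(t,V)}_p\le g_K(t)\norm{U-V}_\infty
\end{equation}
for all $K$-valued $U,V$. Equation \eqref{eq:cont} is the case $F=\rho u$, $\cO=\R$.

As is customary for rough noise, the equations are understood in It\^o form. The correction term is
$$
\cL=\Div(A\nabla\,\cdot\,),\qquad A=\frac\nu2\sum_ka_k\otimes a_k ,
$$
and $A$ is smooth (Section \ref{sec:noise}). It is not a viscosity: in the formal energy balance it is cancelled exactly by the quadratic variation.

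\begin{definition}[bounded weak solution, It\^o formulation]
A \emph{local solution} of \eqref{eq:sys} is a pair $(U,\tau)$, where $\tau$ is a stopping time and $U$ is an adapted process on $[0,\tau]$, weakly continuous in $L^2(M)$, with values in some compact subset of $\cO$. We require that for all $\phi\in C^\infty(M)$, almost surely for all finite $t\le\tau$,
\begin{equation}\label{eq:weak}
\begin{split}
\ip{U(t)}{\phi}=\ip{U_0}{\phi}&+\int_0^t\bigl(\ip{F(s,U)}{\nabla\phi}+\ip{U}{\cL\phi}\bigr)\,ds\\
&+\sqrt\nu\sum_k\int_0^t\ip{U}{a_k(\phi)}\,dW^k .
\end{split}
\end{equation}
We call $U$ a \emph{solution on $[0,\tau_*)$} if $(U,\tau_j)$ is a local solution for some sequence $\tau_j\uparrow\tau_*$, and a \emph{global solution} if $\tau_*=\infty$.
\end{definition}

When $\cO=\R^J$, a global solution is just a weak solution that is almost surely bounded on bounded time intervals. The stochastic basis is arbitrary, so uniqueness below is pathwise uniqueness.

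\begin{theorem}[well-posedness, random velocity]\label{thm:main}
Assume \eqref{eq:LPS}, and let $\nu>0$ and $\rho_0\in L^\infty(M)$. Let $u$ be progressively measurable with $\int_0^T\norm{u}_p^q\,dt<\infty$ almost surely for every $T$. Then \eqref{eq:cont} has a global solution $\rho$, and every local solution agrees with it. If $\rho_0\ge0$, then $\rho\ge0$. If $\int_0^T\norm u_p^q\,dt\le R$ almost surely, then
\begin{equation}\label{eq:mainest}
\EE\sup_{t\le T}\norm{\rho(t)}_\infty^q\le Ce^{CR}\norm{\rho_0}_\infty^q,\qquad C=C(M,h,\alpha,\nu,p,q).
\end{equation}
\end{theorem}

Every pair with $2/q+d/p<1$ satisfies \eqref{eq:LPS} for small $\alpha$. In particular, for each $p>d+2$ there is a noise for which $u\in L^p_{t,x}$ is the only assumption needed. Bounded velocities are allowed for every $\alpha<1/2$. Apart from the case of equality, \eqref{eq:LPS} cannot be improved.

\begin{theorem}[sharpness]\label{thm:sharp}
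Let $\alpha\in(0,1)$, $\nu>0$ and $p,q\in[1,\infty]$ satisfy $(2-2\alpha)/q+d/p>1-2\alpha$. On a suitable stochastic basis there is a progressively measurable $u$, with $\norm u_{L^q(0,\infty;L^p)}\le1$, such that every local solution $(\rho,\tau)$ of \eqref{eq:cont} with $\rho_0=1$ has $\tau=0$ almost surely.
\end{theorem}

Thus for $\alpha>1/2$ even a bounded velocity can destroy boundedness instantly. Since Theorem \ref{thm:main} asks for no structure in $u$, its proof extends to nonlinear problems.

\begin{theorem}[well-posedness, systems]\label{thm:sys}
Assume \eqref{eq:LPS} and \eqref{eq:flux}. Let $\nu>0$, and let $U_0$ be a measurable function on $M$ with values in a compact convex set $K_0\subset\cO$.
\begin{enumerate}
\item There are a stopping time $\tau_*>0$ and a solution $U$ of \eqref{eq:sys} on $[0,\tau_*)$ such that every local solution $(V,\tau)$ with datum $U_0$ has $\tau\le\tau_*$ and $V=U$ on $[0,\tau)$. On $\{\tau_*<\infty\}$, $U$ leaves every compact subset of $\cO$.
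\item Let $\bar U_0$ be the mean of $U_0$, and suppose that $\Div F(t,\bar U_0)=0$. Suppose that the closed $\delta$-neighbourhood $K$ of $K_0$ lies in $\cO$, and that the second bound in \eqref{eq:flux} holds on $K$ with a constant $L$ in place of $g_K$. Then, with $C=C(M,h,\alpha,p,q,J)$ and for $\nu\ge CL$,
$$
\P(\tau_*<\infty)\le C\left(\frac{L\,\|U_0-\bar U_0\|_\infty}{\nu\,\delta}\right)^q .
$$
\end{enumerate}
\end{theorem}

The main example is the compressible Euler system with transport noise on the flat torus:
\begin{equation}\label{eq:euler}
\begin{aligned}
d\rho+\Div\mathbf m\,dt+\sqrt\nu\sum_k\Div(\rho a_k)\circ dW^k&=0,\\
d\mathbf m+\Div\Bigl(\frac{\mathbf m\otimes\mathbf m}\rho+P(\rho)I\Bigr)dt+\sqrt\nu\sum_k\Div(\mathbf m\otimes a_k)\circ dW^k&=0 .
\end{aligned}
\end{equation}

\begin{corollary}[compressible Euler equations]\label{cor:euler}
Let $d\ge2$, $0<\alpha<1/2$, and let $P$ be locally Lipschitz on $(0,\infty)$. Let $\rho_0,\mathbf m_0\in L^\infty(\mathbb T^d)$ with $\inf\rho_0>0$. For every $\nu>0$, system \eqref{eq:euler} has a unique maximal solution among weak solutions that are bounded and bounded away from vacuum. Its lifetime $\tau_*$ is almost surely positive. For every $q<\infty$ we have $\P(\tau_*<\infty)\le C_q\,\nu^{-q}$, with $C_q$ independent of $\nu$.
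\end{corollary}

Without noise, uniqueness in this class fails even under the entropy condition \cite{DS,CDK}, and it still fails under additive or linear multiplicative forcing \cite{BFH}. For smooth transport noise, measure-valued solutions and weak--strong uniqueness are obtained in \cite{BBM}. Global existence with high probability under strong transport noise was proved for certain viscous equations in \cite{FGL}. Here there is no viscosity and the data may be discontinuous.

If conservation of mass controls the velocity, blow-up is excluded almost surely, however weak the noise.

\begin{corollary}[aggregation equations]\label{cor:agg}
Let $0<\alpha<1/2$ and $d/(1-2\alpha)<p<\infty$. Let $\mathcal K(x,y)\in T_xM$ be measurable with $\sup_y\norm{\mathcal K(\cdot,y)}_p<\infty$. For every $\nu>0$ and $0\le\rho_0\in L^\infty(M)$, equation \eqref{eq:cont} with $u=\int_M\mathcal K(\cdot,y)\rho(y)\,dV_h(y)$ has a unique global solution.
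\end{corollary}

This includes attractive kernels with the singularity of $-\nabla|x-y|$, which on $\R^d$ cause blow-up in finite time in the absence of noise \cite{BCL}.

All the positive results come from the following estimate. For a uniformly parabolic equation it would be the classical bound of Aronson and Serrin \cite{AS}.

\begin{theorem}[maximal inequality]\label{thm:max}
Assume \eqref{eq:LPS}, and let $F$ be a progressively measurable vector field with $\EE\int_0^\infty\norm F_p^q\,dt<\infty$. The equation
\begin{equation}\label{eq:lin}
d\theta+\Div F\,dt+\sqrt\nu\sum_k\Div(\theta a_k)\circ dW^k=0,
\end{equation}
with $\theta(0)=0$, has a unique weak solution $\Psi[F]$ in $L^2_{\rm loc}([0,\infty);L^2(\Omega\times M))$, and
\begin{equation}\label{eq:max}
\EE\sup_{t\ge0}\norm{\Psi[F](t)}_\infty^q+\EE\int_0^\infty\norm{\Psi[F]}_\infty^q\,dt\le C\,\EE\int_0^\infty\norm F_p^q\,dt .
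\end{equation}
\end{theorem}

The parabolic proof of \eqref{eq:max} tests the equation with a nonlinear function of $\theta$ and absorbs the source into a full gradient. The noise supplies less than $1-\alpha$ derivatives, so this route is closed. We argue by duality instead, one frequency at a time.

Section \ref{sec:noise} splits the noise into spatial scales. Section \ref{sec:hom} proves anomalous regularization on $M$ and deduces high-moment bounds for the homogeneous equation by the methods of Nash \cite{Na} and Moser \cite{Mo}. In flat space, the regularization estimate is due to \cite{GGM,DGP,Ro}. The use of two-point functions, and the passage from regularity to integrability, also appear in \cite{DGP,GLP}.

The new step is in Sections \ref{sec:coarse} and \ref{sec:Linf}. Take a source of frequency $N$ and condition on the noise at scales somewhat larger than $1/N$. The conditional mean of the transported source then dies out in a time of about $N^{2\alpha-2}$. What remains of its pairing with the dual solution is a \emph{backward} martingale driven by the small scales. Its bracket is small because these scales are nearly uncorrelated in space. This gives moments of all orders, and hence a supremum bound. Sections \ref{sec:linear} and \ref{sec:proofs} prove the main results, and Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}.

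We do not treat equality in \eqref{eq:LPS}, and we do not claim that solutions of \eqref{eq:euler} are global with probability one.

\section{Background material}

\subsection{Geometric framework}
We normalize the volume of $M$ to be one. We write $\ip\cdot\cdot$ for the $L^2$ pairing, $\norm\cdot_p$ for the $L^p(M)$ norm, $\bar g$ for the mean of $g$, and $r=r(x,y)$ for the geodesic distance. Vector fields are identified with $1$-forms and act on functions as derivations. A divergence-free field is an antisymmetric operator.

Set $\norm g_{H^s}=\|(1-\Delta)^{s/2}g\|_2$. We use three standard inequalities. For $0<\gamma<1$ and $r_1>0$,
\begin{align}
\norm g_{H^\gamma}^2&\le C\iint_{r\le r_1}\frac{|g(x)-g(y)|^2}{r^{d+2\gamma}}\quad\text{if }\bar g=0,\label{eq:gagl}\\
\norm g_{2\chi}&\le C\norm g_{H^\gamma},\qquad \chi=d/(d-2\gamma).\label{eq:sob}
\end{align}
For $K>1+d/2$ and $R\ge1$,
\begin{equation}\label{eq:GN}
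\norm{\nabla g}_\infty\le C\bigl(R\norm g_\infty+R^{1+d/2-K}\norm g_{H^K}\bigr).
\end{equation}

Let $\Box=d\delta+\delta d$ be the Hodge Laplacian on functions or on $1$-forms. By \cite[Theorems 2.26 and 2.30]{BGV} there are smooth kernels $\Phi_j$, supported near the diagonal, with $\Phi_0(x,x)=\mathrm{Id}$ and the following property. For any $l,L$ and all large $j_1$,
\begin{equation}\label{eq:heat}
e^{-t\Box}(x,y)=(4\pi t)^{-d/2}e^{-r^2/4t}\sum_{j\le j_1}t^j\Phi_j(x,y)+O(t^L)
\end{equation}
in $C^l(M\times M)$, for $0<t\le1$.

Choose $\varphi\in C_c^\infty((1/4,4))$ with $\sum_{N\in2^{\mathbb Z}}\varphi(\lambda/N^2)=1$ for $\lambda>0$, and put $\Pi_N=\varphi(-\Delta/N^2)$. This operator vanishes for small $N$. Its range lies in $\mathcal E_N$, the span of the eigenfunctions of $-\Delta$ with eigenvalues in $[N^2/4,4N^2]$. For any $\tilde\varphi\in C_c^\infty(\R)$, the operators $\tilde\varphi(-\Delta/N^2)$, $N\ge1$, are uniformly bounded on $L^\infty$ \cite[Corollary 2.2]{BGT}. Taking $\tilde\varphi(\lambda)=\varphi(\lambda)e^\lambda$ and using \eqref{eq:heat}, we get
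\begin{equation}\label{eq:bern}
\norm{\Pi_N\Div F}_\infty\le CN^{1+d/p}\norm F_p .
\end{equation}

\subsection{Stochastic framework}
The filtration $(\cF_t)$ satisfies the usual conditions, and the $W^k$ are $(\cF_t)$-Brownian motions. The norm of $L^w(\Omega)$ is written $\norm\cdot_{L^w_\omega}$. Constants never depend on the stochastic basis. We may therefore restart any estimate at a stopping time $\tau$, conditionally on an event of $\cF_\tau$.

Let $Y$ be the terminal value of a continuous martingale started at zero, and let $V$ be its bracket. For $\lambda>0$ put $\xi=(\lambda|Y|-\lambda^2V/2)_+$. The two exponential supermartingales give
\begin{equation}\label{eq:exp}
|Y|\le\lambda V/2+\xi/\lambda,\qquad \EE e^\xi\le3 .
\end{equation}

\section{The noise and its two-point operator}\label{sec:noise}

\subsection{Decomposition into scales}
For $\ell>0$ define
$$
b_{\ell,k}=c_d\,\ell^{d/2+1}\lambda_k^{1/2}e^{-\ell^2\lambda_k/2}e_k,\qquad Q_\ell(x,y)=\sum_kb_{\ell,k}(x)\otimes b_{\ell,k}(y),
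$$
where $c_d^2=4(4\pi)^{d/2}/(d-1)$. The next lemma is proved in the appendix.

\begin{lemma}[noise at one scale]\label{lem:scale}
For every $l\ge0$ the following hold.
\begin{enumerate}
\item $\sum_k|\nabla^lb_{\ell,k}|^2\le C_l\,\ell^{-2l}e^{-c\ell^2}$ on $M$.
\item $\|\tfrac12Q_\ell(x,x)-h^{-1}\|_{C^l(M)}\le C_l\,\ell^2$ for $\ell\le1$.
\item $\sum_k\ip{b_{\ell,k}}{X}^2\le C\ell^d\norm X_2^2$ for every vector field $X$.
\item $Q_\ell$ is bounded in $C^l$, uniformly in $\ell$, on compact sets off the diagonal. In normal coordinates, uniformly in their centre, $Q_\ell(\ell z,\ell z')\to Q_*(z-z')$ in $C^l_{\rm loc}$ as $\ell\to0$, where
$$
Q_*(z)=\frac4{d-1}(\nabla^2-I\Delta)e^{-|z|^2/4}.
$$
\end{enumerate}
\end{lemma}

Let $\mu(d\ell)=2\alpha\ell^{2\alpha-1}d\ell$. A Gamma integral gives
$$
\int_0^\infty b_{\ell,k}(x)\otimes b_{\ell,k}(y)\,\mu(d\ell)=\nu_0\,a_k(x)\otimes a_k(y),\qquad \nu_0=\alpha c_d^2\,\Gamma(\tfrac d2+1+\alpha).
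$$
The time change $t\mapsto\nu_0t/\nu$ turns the intensity $\nu$ into $\nu_0$ and multiplies the flux by $\nu_0/\nu$. \emph{From now on $\nu=\nu_0$.} Then $A=\frac12\int Q_\ell(x,x)\,\mu(d\ell)$, which is smooth by Lemma \ref{lem:scale}.

Put $\ell_j=2^{-j}$, and cut $(0,\infty)$ into the intervals $(1,\infty)$, for $j=0$, and $(\ell_j,\ell_{j-1}]$, for $j\ge1$. For $i=(j,k)$, let $\sigma_i$ be the positive multiple of $e_k$ such that $\sigma_i\otimes\sigma_i$ is the $\mu$-integral of $b_{\ell,k}\otimes b_{\ell,k}$ over the $j$th interval. Enlarge the basis by independent Brownian motions and apply, for each $k$, an orthogonal transformation in the index $j$. This gives independent Brownian motions $B^i$ with
$$
\sum_i\sigma_iB^i=\sqrt\nu\sum_ka_kW^k .
$$
Write $I_n=\{(j,k):j\le n\}$ for the modes at scales above $\ell_n$. Lemma \ref{lem:scale} yields
\begin{gather}
A_n:=\frac12\sum_{i\notin I_n}\sigma_i\otimes\sigma_i=\ell_n^{2\alpha}(h^{-1}+E_n),\qquad \norm{E_n}_{C^l}\le C_l\,\ell_n^2,\label{eq:tail}\\
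\sum_{i\notin I_n}\ip{\sigma_i}X^2\le C\ell_n^{d+2\alpha}\norm X_2^2 .\label{eq:bessel}
\end{gather}
We only use levels $n$ so large that $A_n$ is positive definite.

\subsection{The two-point operator}
For a vector field $b$ on $M$, let $\hat b=b(x)\cdot\nabla_x+b(y)\cdot\nabla_y$ on $M\times M$. Set
$$
\bL_\ell=\frac12\sum_k\hat b_{\ell,k}^{\,2},\qquad \bL=\int_0^\infty\bL_\ell\,\mu(d\ell)=\cL_x+\cL_y+Q(x,y):\nabla_x\nabla_y,
$$
where $Q=\int Q_\ell\,\mu(d\ell)$. These operators are symmetric, because the fields are divergence free. Fix $r_0<1$ smaller than the injectivity radius.

\begin{lemma}[two-point operator]\label{lem:two}\leavevmode
\begin{enumerate}
\item The coefficients of $\bL$ are continuous. Off the diagonal they are smooth and $\bL$ is strictly elliptic.
\item Let $H=\Phi(r)$. At a point where $0<r\le r_0$ and $r|\Phi'|+r^2|\Phi''|\le\Gamma$,
$$
|\bL_\ell H|\le\frac{C\Gamma}{\max(\ell,r)^2},\qquad \sum_k|\hat b_{\ell,k}H|^2\le\frac{C\Gamma^2}{\max(\ell,r)^2}.
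$$
In particular $|\bL H|\le C\Gamma r^{2\alpha-2}$.
\item For $\beta>0$, uniformly as $r\to0$,
$$
r^{\beta+2-2\alpha}\,\bL r^{-\beta}\to c_\alpha\beta(\beta-d+2-2\alpha),\qquad c_\alpha>0 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Regularity follows from Lemma \ref{lem:scale}. Suppose the principal symbol vanishes on $(X,Y)$ at a point with $x\ne y$. Then $(e(x),X)_h+(e(y),Y)_h=0$ for every $e=e_k$, hence for every smooth coexact $e$. Since $d\ge2$, such a field can take any prescribed values at $x$ and $y$. So $X=Y=0$.

(2) In a chart, use the variables $x$ and $z=y-x$. Then $|\partial_x^i\partial_z^jH|\le C\Gamma r^{-j}$ for $1\le i+j\le2$. If $\ell\le r$, it suffices to note that the coefficients of $\bL_\ell$ are bounded, by parts (1) and (2) of Lemma \ref{lem:scale}. If $\ell\ge r$, write $\hat b=b(x)\cdot\partial_x+\delta b\cdot\partial_z$ with $\delta b=b(x+z)-b(x)$. In the $\ell^2$ norm over $k$,
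$$
|\delta b|\le Cr/\ell,\qquad|\partial_x\delta b|\le Cr/\ell^2,\qquad|\partial_z\delta b|\le C/\ell .
$$
Expanding $\hat bH$ and $\hat b^2H$ gives the claim; for $\ell\ge1$ we also use the exponential factor in Lemma \ref{lem:scale}(1).

(3) Substituting $\ell=r\ell'$, the quantity in question is $\int r^{\beta+2}(\bL_{r\ell'}r^{-\beta})\,\mu(d\ell')$. By (2) the integrand is at most $C\max(\ell',1)^{-2}$, which is $\mu$-integrable. Take normal coordinates at $x$ and dilate them by $1/r$. As $r\to0$, the metric and the distance converge smoothly to the Euclidean ones. By Lemma \ref{lem:scale}(4), the integrand converges to
$$
\Div_z\bigl((Q_*(0)-Q_*(z/\ell'))\nabla_z|z|^{-\beta}\bigr)\quad\text{at }|z|=1 .
$$
Now $Q_*(z)z=2e^{-|z|^2/4}z$, and $\int2(1-e^{-|z|^2/4\ell'^2})\,\mu(d\ell')=c_\alpha|z|^{2\alpha}$ with $0<c_\alpha<\infty$. By dominated convergence, the limit is $c_\alpha\Div(|z|^{2\alpha}\nabla|z|^{-\beta})$ at $|z|=1$. This is the stated number.
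\end{proof}

We will use the cut-off functions $\chi_\eps=\chi_1(r/\eps)$, where $\chi_1$ is smooth, $0\le\chi_1\le1$, $\chi_1=0$ on $[0,1]$, and $\chi_1=1$ on $[2,\infty)$.

\section{Smooth noise and the homogeneous equation}\label{sec:hom}

\subsection{Approximate equations}
The equation of \emph{level $n$} keeps only the modes in $I_n$, but all of the It\^o correction:
\begin{equation}\label{eq:level}
d\theta+\sum_{i\in I_n}\sigma_i(\theta)\,dB^i=\cL\theta\,dt+f\,dt .
\end{equation}
In Stratonovich form, $\cL\theta$ is replaced by $\Div(A_n\nabla\theta)$. The retained noise is smooth and generates a flow of volume-preserving diffeomorphisms. Composition with this flow turns \eqref{eq:level} into a parabolic equation in divergence form, which can be solved path by path. We refer to \cite[Chapters 4 and 6]{Ku} and \cite{Rz} for this classical theory.

Let $S^n_{s,t}$ be the solution operator for $f=0$, and let $S^n_t=S^n_{0,t}$. For progressively measurable $f$, the solution with zero datum is $\int_0^tS^n_{s,t}f_s\,ds$. We use the following properties.
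\begin{enumerate}
\item[(S1)] $S^n_{s,t}$ depends only on the increments of the noise on $[s,t]$, and $S^n_{u,t}S^n_{s,u}=S^n_{s,t}$. It preserves positivity, constants and means. Hence it contracts every $L^p$ and satisfies Jensen's inequality.
\item[(S2)] $\norm{S^n_tg}_2^2+\int_0^t\sum_{i\notin I_n}\norm{\sigma_i(S^n_ug)}_2^2\,du=\norm g_2^2$.
\item[(S3)] The process $((S^n_{t-u,t})^*\phi)_{0\le u\le t}$ has the law of $(S^n_u\phi)_{0\le u\le t}$. Indeed, it solves the same equation driven by $B_{t-u}-B_t$.
\item[(S4)] Let $m\le n$ and let $g$ be $\cF_s$-measurable. The conditional expectation of $S^n_{s,t}g$, given $\cF_s$ and the increments of $(B^i)_{i\in I_m}$ on $[s,t]$, is $S^m_{s,t}g$. This follows by conditioning \eqref{eq:level}.
\item[(S5)] For smooth $g$, all $C^l$ norms of $S^n_tg$ have moments of every order, locally uniformly in $t$.
\end{enumerate}
Only the bounds in (S5) depend on $n$, and we use them only qualitatively. All other constants below are independent of $n$.

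\subsection{Anomalous regularization}
Fix $\gamma\in(0,1-\alpha)$.

\begin{lemma}[gain of regularity]\label{lem:reg}
If $\bar g=0$, then $\EE\int_0^\infty\norm{S^n_tg}_{H^\gamma}^2\,dt\le C\norm g_2^2$.
\end{lemma}

\begin{proof}
By density we may assume that $g$ is smooth. Let $\beta=d-2+2\alpha+2\gamma$, so that $0<\beta<d$. By Lemma \ref{lem:two}(3), there is $r_2\le r_0$ such that $\bL r^{-\beta}\ge c\,r^{-d-2\gamma}$ for $r\le r_2$. Choose a smooth convex $\Phi$ with $\Phi=0$ on $[0,r_2^{-\beta}]$ and $\Phi'=1$ on $[2r_2^{-\beta},\infty)$. Put $H=\Phi(r^{-\beta})$. By convexity, off the diagonal,
$$
\bL H\ge\Phi'(r^{-\beta})\,\bL r^{-\beta}\ge c\,r^{-d-2\gamma}\one_{r\le r_1}
$$
for some $r_1>0$. Also $\sup_x\int H(x,y)\,dV_h(y)<\infty$.

Let $\theta=S^n_tg$, $\Theta=\theta(x)-\theta(y)$ and $D=\EE\Theta^2$. Since $d\Theta+\sum_{i\in I_n}\hat\sigma_i\Theta\,dB^i=\bL\Theta\,dt$, It\^o's formula gives
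$$
\partial_tD=\bL D-\EE\sum_{i\notin I_n}(\hat\sigma_i\Theta)^2 .
$$
Test this with $H\chi_\eps$. We have $(\hat\sigma_i\Theta)^2\le2\sigma_i(\theta)(x)^2+2\sigma_i(\theta)(y)^2$, so (S2) implies
\begin{align*}
\int_0^T\!\!\iint D\,\bL(H\chi_\eps)\,dt
&\le\iint HD(T)+\EE\int_0^T\!\!\iint H\sum_{i\notin I_n}(\hat\sigma_i\Theta)^2\,dt\\
&\le C\norm g_2^2 .
\end{align*}
By (S5), $D\le C(n,T,g)\,r^2$. So by Lemma \ref{lem:two}(2), the region $r\le2\eps$ contributes $O(\eps^{2-2\gamma})$ to the left side. Let $\eps\to0$ and then $T\to\infty$, and apply \eqref{eq:gagl}.
\end{proof}

\subsection{High moments}

\begin{lemma}[Nash and Moser estimates]\label{lem:NM}
Let $w\ge2$ and $0<T\le1$. Then
\begin{align}
\Bigl\|\int_T^\infty\norm{S^n_tg}_{H^\gamma}^2\,dt\Bigr\|_{L^w_\omega}&\le C_wT^{-d/2\gamma}\norm g_1^2&&\text{if }\bar g=0,\label{eq:nash}\\
\EE\norm{S^n_Tg}_\infty^w&\le CT^{-d/2\gamma}\norm g_w^w,\label{eq:moser}\\
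\EE\norm{S^n_tg}_\infty^w&\le Ce^{-ct}\norm g_\infty^w&&\text{if }\bar g=0,\ t\ge0.\label{eq:decay}
\end{align}
\end{lemma}

\begin{proof}
We drop the index $n$. Let $g\in L^2$ with $\bar g=0$, and put $X_s=\int_s^\infty\norm{S_tg}_{H^\gamma}^2dt$. By Lemma \ref{lem:reg} and (S1), $\EE[X_s\,|\,\cF_s]\le C\norm g_2^2$ for all $s$. Write $X_0^j$ as $j!$ times an integral over ordered times, and condition successively (Khasminskii's argument). This gives $\EE X_0^j\le j!\,(C\norm g_2^2)^j$. Restarting at time $s$, we obtain
\begin{equation}\label{eq:khas}
\norm{X_s}_{L^w_\omega}\le C_w\,y(s)^2,\qquad y(s):=\bigl\|\norm{S_sg}_2\bigr\|_{L^{2w}_\omega}.
\end{equation}

By \eqref{eq:sob} and H\"older's inequality, $\norm\theta_2\le C\norm\theta_{H^\gamma}^\vartheta\norm\theta_1^{1-\vartheta}$ with $\vartheta=d/(d+2\gamma)$. The $L^1$ and $L^2$ norms of $S_tg$ are nonincreasing, so
$$
\norm{S_tg}_2\le C\norm g_1^{1-\vartheta}\bigl(X_{t/2}/t\bigr)^{\vartheta/2}.
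$$
With \eqref{eq:khas}, this gives $y(t)\le C\norm g_1^{1-\vartheta}t^{-\vartheta/2}y(t/2)^\vartheta$. Note that $\vartheta/2=(1-\vartheta)d/4\gamma$. Hence the finite number $y_*=\sup_{t\le1}t^{d/4\gamma}y(t)$ satisfies $y_*\le C\norm g_1^{1-\vartheta}y_*^\vartheta$. So $y_*\le C\norm g_1$, and \eqref{eq:nash} follows from \eqref{eq:khas}.

Now let $g$ have any mean. Lemma \ref{lem:reg}, \eqref{eq:sob} and the monotonicity of the $L^{2\chi}$ norm give $\EE\norm{S_tg}_{2\chi}^2\le Ct^{-1}\norm g_2^2$ for $t\le1$. Let $p_j=2\chi^j$. Since $|S_tg|^{p_j/2}\le S_t|g|^{p_j/2}$, Jensen's inequality in $\omega$ yields
$$
\EE\norm{S_tg}_{p_{j+1}}^2\le(C/t)^{\chi^{-j}}\norm g_{p_j}^2 .
$$
Apply this on consecutive time intervals of lengths $2^{-j-1}T$, $j\ge0$. As $\sum_j\chi^{-j}=d/2\gamma$, we get \eqref{eq:moser} for $w=2$. For general $w$, apply that case to $|g|^{w/2}$.

Finally, if $\bar g=0$, Lemma \ref{lem:reg} and monotonicity give $\EE\norm{S_tg}_2^2\le C\norm g_2^2/t$. By iteration this quantity decays exponentially. Then \eqref{eq:decay} follows from \eqref{eq:moser} and the bound $\norm{S_tg}_\infty^w\le\norm g_\infty^{w-2}\norm{S_tg}_\infty^2$.
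\end{proof}

\section{High frequencies under coarse noise}\label{sec:coarse}

The natural time scale of the level $m$ equation is $t_m=\ell_m^{2-2\alpha}$. We show that over this time, data oscillating well below the scale $\ell_m$ are essentially erased.

\begin{lemma}[coarse equation]\label{lem:coarse}
Let $0<\eps<1$ and $L>0$. For large $N$, choose $m$ with $N^{\eps-1}\le\ell_m<2N^{\eps-1}$. Let $g\in\mathcal E_N$ with $\norm g_\infty\le1$, and put $G_t=S^m_tg$. Then
$$
\EE\norm{G_{t_m}}_\infty\le CN^{-L},\qquad\norm{\nabla G_t}_\infty\le CN^{1+\eps}+Z_t\quad(t\le t_m),
$$
where $Z_t\ge0$ satisfies $\EE Z_t^2\le CN^{-L}$. Here $C$ depends on $\eps$ and $L$, but not on $N$ or $g$.
\end{lemma}

\begin{proof}
Let $\ell=\ell_m$ and $\Lambda=1-\ell^2\Delta$. For $K\in\mathbb Z$ put $\norm g_{(K)}=\|\Lambda^{K/2}g\|_2$. The fields $\sigma_i$ are antisymmetric, so It\^o's formula gives
$$
\frac d{dt}\EE\norm G_{(K)}^2=\frac12\sum_{i\in I_m}\EE\ip{[\sigma_i,[\sigma_i,\Lambda^K]]G}G+2\,\EE\ip{\Lambda^KG}{\Div(A_m\nabla G)}.
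$$
By Lemma \ref{lem:comm} in the appendix, the first term is at most
$$
C_K\int_\ell^\infty\ell'^{-2}\mu(d\ell')\;\EE\norm G_{(K)}^2\le C_Kt_m^{-1}\,\EE\norm G_{(K)}^2 .
$$
By \eqref{eq:tail} and the same lemma, the second is at most
$$
2t_m^{-1}\,\EE\bigl(\norm G_{(K)}^2-\norm G_{(K+1)}^2\bigr)+C_K\,\ell^2t_m^{-1}\,\EE\norm G_{(K+1)}^2 .
$$
So once $\ell$ is small, depending on $K$,
$$
t_m\frac d{dt}\EE\norm G_{(K)}^2+\EE\norm G_{(K+1)}^2\le C_K\,\EE\norm G_{(K)}^2 .
$$

Fix a large positive integer $K$. Apply Gr\"onwall's lemma to $\EE\norm G_{(K)}^2$, and to the sum $\sum_{j=0}^{K+d}\frac{(t/t_m)^j}{j!}\EE\norm G_{(j-K)}^2$. Since $g\in\mathcal E_N$, we obtain
$$
\sup_{t\le t_m}\EE\norm{G_t}_{(K)}^2\le C(\ell N)^{2K},\qquad\EE\norm{G_{t_m}}_{(d)}^2\le C\norm g_{(-K)}^2\le C(\ell N)^{-2K}.
$$
We have $\ell N\ge N^\eps$ and $\norm G_\infty\le C\ell^{-d}\norm G_{(d)}$. So the second bound proves the first assertion if $K$ is large.

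The first bound gives $\EE\norm{G_t}_{H^K}^2\le CN^{2K}$. Use \eqref{eq:GN} with $R=N^{1+\eps}$, recalling that $\norm{G_t}_\infty\le1$. The second assertion then holds with $Z_t=CR^{1+d/2-K}\norm{G_t}_{H^K}$, because $\EE Z_t^2\le CN^{(1+\eps)(d+2)-2\eps K}$.
\end{proof}

\section{$L^\infty$ estimate by duality}\label{sec:Linf}

\subsection{A single frequency}
The following proposition is the heart of the paper. It says that a source of frequency $N$ is remembered, in the supremum norm, only for a time of about $N^{2\alpha-2}$.

\begin{proposition}[source of one frequency]\label{prop:key}
Let $0<\kappa<2-2\alpha$ and $N\le2^n$. Let $f$ be progressively measurable with $f_s\in\mathcal E_N$ and $\norm{f_s}_\infty\le1$. Then $\Psi(t)=\int_0^tS^n_{s,t}f_s\,ds$ satisfies
$$
\EE\sup_{t\le1}\norm{\Psi(t)}_\infty\le C_\kappa N^{-\kappa}.
$$
\end{proposition}

\begin{proof}
Since $\norm{\Psi(t)}_\infty\le1$, we may assume that $N$ is large. Choose $\gamma<1-\alpha$ and $\eps>0$ such that
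$$
(1-\eps)(1-\alpha)>\gamma,\qquad\kappa':=2\gamma-\eps(d+4)/2>\kappa .
$$
Take $m$ as in Lemma \ref{lem:coarse}. Then $m\le n$ and $t_m\le T_0:=N^{-2\gamma}$.

Fix $t\le1$, $w\ge2$, and a smooth $\phi$ with $\bar\phi=0$ and $\norm\phi_1\le1$. Put $\psi_u=(S^n_{u,t})^*\phi$. Then $\norm{\psi_u}_1\le1$, and
$$
\ip{\Psi(t)}\phi=\int_0^t\ip{f_s}{\psi_s}\,ds,\qquad|\ip{f_s}{\psi_s}|\le1 .
$$

\smallskip
\texttt{Step 1:} a backward martingale.

\smallskip\noindent
Fix $s\le t-t_m$. For $u\in[s,s+t_m]$ put $G_u=S^m_{s,u}f_s$ and $Y_u=\ip{G_u}{\psi_u}$. Let $\mathcal G_u$ be generated by $\cF_s$, by the increments of $(B^i)_{i\in I_m}$ on $[s,u]$, and by the increments of all the $B^i$ on $[u,t]$. These $\sigma$-algebras decrease in $u$. The function $\psi_u$ is $\mathcal G_u$-measurable, and $\ip{f_s}{\psi_s}=\langle S^n_{s,u}f_s,\psi_u\rangle$. So (S4) gives
$$
Y_u=\EE\bigl[\ip{f_s}{\psi_s}\,\big|\,\mathcal G_u\bigr].
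$$
Thus $Y$ is a bounded continuous martingale in reversed time, with $Y_s=\ip{f_s}{\psi_s}$. Here we have used that $f$ is adapted.

To find its bracket, let $u<u'$. The equations of levels $n$ and $m$ have the same drift, so by (S5)
\begin{align*}
Y_u-Y_{u'}&=\ip{(S^n_{u,u'}-S^m_{u,u'})G_u}{\psi_{u'}}\\
&=-\sum_{i\in I_n\setminus I_m}\ip{\sigma_i(G_u)}{\psi_{u'}}(B^i_{u'}-B^i_u)+O(u'-u)
\end{align*}
in $L^2(\Omega)$. The coefficients are continuous in $(u,u')$, and they decay rapidly in $i$. Summing squares along partitions, we find that the bracket of $Y$ over $[s,s+t_m]$ is
$$
V_s=\int_s^{s+t_m}v_u\,du,\qquad v_u=\sum_{i\in I_n\setminus I_m}\ip{\sigma_i(G_u)}{\psi_u}^2 .
$$

\smallskip
\texttt{Step 2:} size of the bracket.

\smallskip\noindent
Since $\sum_i|\sigma_i|^2\le C$ and $\norm{\psi_u}_1\le1$, we have the crude bound $v_u\le C\norm{\nabla G_u}_\infty^2$.

For a better one, split $\psi_u=\psi^<+\psi^>$ spectrally at the eigenvalue $N^2$. As $\Div\sigma_i=0$,
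$$
\ip{\sigma_i(G_u)}{\psi_u}=\ip{\sigma_i}{\psi^>\nabla G_u-G_u\nabla\psi^<}.
$$
Using \eqref{eq:bessel} and $\norm{G_u}_\infty\le1$, we get
$$
v_u\le C\ell_m^{d+2\alpha}\bigl(N^{-\gamma}\norm{\nabla G_u}_\infty+N^{1-\gamma}\bigr)^2\norm{\psi_u}_{H^\gamma}^2 .
$$
Apply Lemma \ref{lem:coarse} from time $s$, conditionally on $\cF_s$. Use the last bound when $Z_u\le N^{1+\eps}$, and the crude bound otherwise. This gives $V_s\le V_s'+V_s''$, where
$$
V_s'=C\ell_m^{d+2\alpha}N^{2-2\gamma+2\eps}\int_s^{s+t_m}\norm{\psi_u}_{H^\gamma}^2\,du,\qquad\EE V_s''\le C_LN^{-L},
$$
and $L$ is as large as we wish. The same lemma gives
$$
\EE|Y_{s+t_m}|\le\EE\norm{G_{s+t_m}}_\infty\le C_LN^{-L}.
$$

\smallskip
\texttt{Step 3:} integration in $s$.

\smallskip\noindent
For $T\in\{T_0,2T_0,4T_0,\dots\}$ with $T\le1$, let $J_T=\{s\in[0,t]:2T<t-s\le4T\}$. If $s\in J_T$, then $s+t_m\le t-T$. Note that $t_m\ell_m^{d+2\alpha}=\ell_m^{d+2}$. By Fubini's theorem, (S3) and \eqref{eq:nash},
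$$
\Bigl\|\int_{J_T}V_s'\,ds\Bigr\|_{L^w_\omega}\le C_w\,\beta_T,\qquad\beta_T:=N^{-d-2\gamma+\eps(d+4)}\,T^{-d/2\gamma}.
$$

Apply \eqref{eq:exp} to $Y_s-Y_{s+t_m}$ with $\lambda=(T/\beta_T)^{1/2}$. Observe that $\lambda\le N^{d/2+1}$. Since $|\ip{f_s}{\psi_s}|\le1$, we obtain for $s\in J_T$
$$
|\ip{f_s}{\psi_s}|\le\lambda V_s'+\frac{\xi_s}\lambda+\min\bigl(1,\ |Y_{s+t_m}|+\lambda V_s''\bigr),\qquad\EE e^{\xi_s}\le3 .
$$
For $L$ large, the last term has $L^w_\omega$ norm at most $CN^{-3}$. Therefore
$$
\Bigl\|\int_{J_T}|\ip{f_s}{\psi_s}|\,ds\Bigr\|_{L^w_\omega}\le C_w\bigl(\lambda\beta_T+T/\lambda+TN^{-3}\bigr).
$$
Here
$$
\lambda\beta_T=T/\lambda=N^{-\kappa'}(T/T_0)^{1/2-d/4\gamma}.
$$
The last exponent is negative because $d>2\gamma$, so we can sum over $T$. The remaining times, $t-s\le2T_0$, contribute at most $2T_0$. Hence $\norm{\ip{\Psi(t)}\phi}_{L^w_\omega}\le C_wN^{-\kappa'}$.

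Since $\Psi(t)$ is continuous and has mean zero, we may let $2\phi$ approximate $\delta_x-1$. We conclude that
\begin{equation}\label{eq:point}
\sup_{t\le1,\;x\in M}\norm{\Psi(t,x)}_{L^w_\omega}\le C_wN^{-\kappa'}\qquad\text{for every }w<\infty .
\end{equation}

\smallskip
\texttt{Step 4:} from moments to the supremum.

\smallskip\noindent
Let $\delta=N^{-2}$ and $s_j=j\delta$. For $t\le\delta$ we have $\norm{\Psi(t)}_\infty\le\delta$. For $t\in[s_{j+1},s_{j+2}]$, (S1) gives
$$
\norm{\Psi(t)}_\infty\le\|S^n_{s_j,s_{j+1}}\Psi(s_j)\|_\infty+2\delta .
$$
The operator here is independent of $\Psi(s_j)$. By \eqref{eq:moser} and \eqref{eq:point},
\begin{align*}
\EE\sup_{t\le1}\norm{\Psi(t)}_\infty
&\le2\delta+\Bigl(\sum_{j<1/\delta}C\delta^{-d/2\gamma}\,\EE\norm{\Psi(s_j)}_w^w\Bigr)^{1/w}\\
&\le2N^{-2}+C_wN^{(2+d/\gamma)/w-\kappa'}.
\end{align*}
Taking $w$ large completes the proof.
\end{proof}

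\subsection{General sources}
For a progressively measurable vector field $F$, define
$$
\Psi^n[F](t)=-\sum_{N\le2^n}\int_0^tS^n_{s,t}\,\Pi_N\Div F_s\,ds .
$$

\begin{proposition}[maximal inequality, level $n$]\label{prop:maxn}
Under \eqref{eq:LPS},
$$
\sum_{l\ge0}\EE\sup_{t\in[l,l+1]}\norm{\Psi^n[F](t)}_\infty^q\le C\,\EE\int_0^\infty\norm F_p^q\,dt .
$$
\end{proposition}

\begin{proof}
We first work on $[0,1]$. Put $X=\sup_{t\le1}\norm{\Psi^n[F](t)}_\infty$ and $Y=\norm F_{L^q(0,1;L^p)}$.

\smallskip
\texttt{Step 1:} if $Y\le1$ almost surely, then $\EE X\le C$.

\smallskip\noindent
By \eqref{eq:LPS} there is $\kappa<2-2\alpha$ with $\kappa(1-1/q)>1+d/p$. For each $N$, split $F$ according to whether $\norm{F_s}_p\le R$ or not, where $R=N^{\kappa/q}$. Both parts are progressively measurable. Apply \eqref{eq:bern} and Proposition \ref{prop:key} to the first part. Apply \eqref{eq:bern} and (S1) to the second, noting that $\int_0^1\norm{F_s}_p\one_{\norm{F_s}_p>R}\,ds\le R^{1-q}$. The term of frequency $N$ thus contributes at most
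$$
CN^{1+d/p}\bigl(RN^{-\kappa}+R^{1-q}\bigr)=2CN^{1+d/p-\kappa(1-1/q)}
$$
to $\EE X$. This is summable over dyadic $N$.

\smallskip
\texttt{Step 2:} $\EE X^q\le C\,\EE Y^q$.

\smallskip\noindent
We use Burkholder's good-$\lambda$ method \cite{Bu}. For $\lambda,\eta>0$, let $\tau$ be the first time at which the continuous process $\norm{\Psi^n[F]}_\infty$ reaches $\lambda$. Let $\tau'$ be the first time at which $\int_0^t\norm F_p^q\,ds$ reaches $(\eta\lambda)^q$. For $t\ge\tau$,
$$
\Psi^n[F](t)=S^n_{\tau,t}\Psi^n[F](\tau)+\Psi^n[F\one_{(\tau,\infty)}](t),
$$
and the first term is bounded by $\lambda$. So on $\{X>2\lambda,\ Y<\eta\lambda\}$ we have $\tau\le1$, and $\|\Psi^n[F\one_{(\tau,\tau']}]\|_\infty$ exceeds $\lambda$ before time $1$. Restart Step 1 at $\tau$, conditionally on $\{\tau\le1\}$. By Markov's inequality,
$$
\P(X>2\lambda,\ Y<\eta\lambda)\le C\eta\,\P(X\ge\lambda).
$$
Integrating against $\lambda^{q-1}d\lambda$ gives $\EE X^q\le2^qC\eta\,\EE X^q+(2/\eta)^q\,\EE Y^q$. Since $X\le C(n)Y$, the left side is finite. Choose $\eta$ small.

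\smallskip
\texttt{Step 3:} long times.

\smallskip\noindent
Let $\Psi_j=\Psi^n[F\one_{[j,j+1]}]$ and $y_j^q=\EE\int_j^{j+1}\norm F_p^q\,dt$. The function $\Psi_j$ vanishes before time $j$. After time $j+1$ it solves the homogeneous equation and has mean zero. By Step 2, (S1) and \eqref{eq:decay},
$$
\Bigl\|\sup_{t\in[l,l+1]}\norm{\Psi_j(t)}_\infty\Bigr\|_{L^q_\omega}\le Ce^{-c(l-j)}y_j,\qquad l\ge j .
$$
Sum over $j$ and use Young's inequality for sequences.
\end{proof}

\section{The linear equation, proof of Theorem \ref{thm:max}}\label{sec:linear}

\subsection{Uniqueness}
Let $\theta\in L^2(\Omega\times(0,T)\times M)$ be a weak solution of \eqref{eq:lin} with $F=0$ and zero datum. Put $D(t,x,y)=\EE[\theta(t,x)\theta(t,y)]$, extended by zero to $t<0$. Apply It\^o's formula to $\ip\theta\phi\ip\theta{\phi'}$ and use the density of tensor products in $C^2(M\times M)$. This shows that $\partial_tD=\bL D$ in the sense of distributions.

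By Lemma \ref{lem:two}(1) and interior parabolic regularity, $D$ is smooth off the diagonal. Hence $\partial_t|D|\le\bL|D|$ there, in the sense of distributions. Testing with $\chi_\eps$ and using Lemma \ref{lem:two}(2), we get
$$
\iint|D(t)|\chi_\eps\le C\eps^{2\alpha-2}\int_0^t\!\!\iint_{r\le2\eps}|D|\,ds\le C\eps^{d-2+2\alpha}\,\EE\int_0^T\norm\theta_2^2\,ds .
$$
The right side tends to zero with $\eps$. So $D=0$, which means that $\EE\ip{\theta(t)}\phi^2=0$ for all $\phi$. Thus $\theta=0$.

\subsection{Existence}
Let $\theta_0$ be $\cF_0$-measurable with $\EE\norm{\theta_0}_\infty^q<\infty$. By (S1) and Proposition \ref{prop:maxn}, the sequences $S^n_t\theta_0$ and $\Psi^n[F]$ are bounded in $L^2(\Omega\times(0,T)\times M)$ for every $T$. Let $S_t\theta_0$ and $\Psi[F]$ be weak limits along a subsequence.

The weak form of \eqref{eq:level} is linear, and the It\^o integral is weakly continuous. Moreover, for smooth $\phi$ we have $\sum_{i\notin I_n}\norm{\sigma_i(\phi)}_2^2\to0$ and $\sum_{N\le2^n}\Pi_N\phi\to\phi-\bar\phi$ in $C^1$. Hence $S_t\theta_0+\Psi[F]$ solves \eqref{eq:lin} with datum $\theta_0$.

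Convex lower semicontinuous functionals are weakly lower semicontinuous. So Proposition \ref{prop:maxn} gives \eqref{eq:max}, at first with an essential supremum in time. Together with the equation, this provides a weakly continuous version, for which the bound holds at all times.

We have worked on the enlarged basis of Section \ref{sec:noise}. Averaging over the added Brownian motions gives a solution on the original basis, and by uniqueness it is the same one. This proves Theorem \ref{thm:max}. \qed

\subsection{Further properties}
The same weak limit, applied to (S1) and \eqref{eq:decay}, shows the following for $\R^J$-valued data. If $\theta_0$ takes values in a closed convex set, then so does $S_t\theta_0$. Moreover, $\norm{S_t\theta_0}_\infty\le\norm{\theta_0}_\infty$, and
\begin{equation}\label{eq:decay2}
\EE\int_0^\infty\|S_t\theta_0-\bar\theta_0\|_\infty^q\,dt\le C\,\EE\|\theta_0-\bar\theta_0\|_\infty^q .
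\end{equation}

Uniqueness also holds up to a stopping time. Indeed, let $\theta$ solve the homogeneous equation with zero datum up to a bounded stopping time $\tau$, with $\EE\sup_{t\le\tau}\norm\theta_\infty^q<\infty$. Restarting from $\theta(\tau)$ extends it to a solution for all times, which must vanish. In particular $\Psi[F]=\Psi[F\one_{[0,\tau]}]$ on $[0,\tau]$ for any stopping time $\tau$, and so
\begin{equation}\label{eq:stopped}
\EE\sup_{t\le\tau}\norm{\Psi[F]}_\infty^q+\EE\int_0^\tau\norm{\Psi[F]}_\infty^q\,dt\le C\,\EE\int_0^\tau\norm F_p^q\,dt .
\end{equation}
By localization, $\Psi[F]$ is defined whenever $F\in L^q_{\rm loc}([0,\infty);L^p)$ almost surely. Every local solution $(U,\tau)$ of \eqref{eq:sys} then satisfies
\begin{equation}\label{eq:mild}
U=S_tU_0+\Psi[F(\cdot,U)\one_{[0,\tau]}]\quad\text{on }[0,\tau].
\end{equation}

\section{Proof of main results, Theorems \ref{thm:main} and \ref{thm:sys}}\label{sec:proofs}

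\subsection{Globally Lipschitz fluxes}

\begin{lemma}[fixed point]\label{lem:fix}
Let $\cO=\R^J$. Suppose that $\norm{F(t,0)}_p\le g(t)$ and that $F(t,\cdot):L^\infty\to L^p$ is Lipschitz with constant $g(t)$, where $g$ is progressively measurable and almost surely in $L^q_{\rm loc}$. Then every bounded datum has a global solution, and every local solution agrees with it. With $\tau_R=\inf\{t:\int_0^tg^q\,ds>R\}$, any two solutions satisfy
\begin{equation}\label{eq:stab}
\EE\sup_{t\le\tau_R}\norm{U-V}_\infty^q\le Ce^{CR}\norm{U_0-V_0}_\infty^q .
\end{equation}
\end{lemma}

\begin{proof}
For an adapted weakly continuous process $U$, put $y_U(R)=\EE\sup_{t\le\tau_R}\norm U_\infty^q$. Let $\mathcal TU=S_tU_0+\Psi[F(\cdot,U)]$. By \eqref{eq:stopped} and the change of variables $R'=\int_0^tg^q\,ds$,
$$
y_{\mathcal TU-\mathcal TV}(R)\le C\,\EE\int_0^{\tau_R}\norm{U-V}_\infty^q\,g^q\,dt\le C\int_0^Ry_{U-V}(R')\,dR' .
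$$
Also $y_{\mathcal T0}(R)\le C(\norm{U_0}_\infty^q+R)$. So the Picard iterates converge on each interval $[0,\tau_R]$, and $\tau_R\uparrow\infty$. The limit is a global solution. The same inequality, together with \eqref{eq:mild} and Gr\"onwall's lemma, gives \eqref{eq:stab}. With $\tau_R\wedge\tau$ in place of $\tau_R$, it gives uniqueness of local solutions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Lemma \ref{lem:fix} applies to $F=\rho u$, with $g=\norm u_p$. Taking $V=0$ in \eqref{eq:stab} gives \eqref{eq:mainest}. It remains to prove positivity, so let $\rho_0\ge0$.

Suppose first that $u$ is smooth in $x$, with derivatives bounded uniformly in $(\omega,t)$. Solve \eqref{eq:level} with $f=-\Div(\theta u)$ and datum $\rho_0$. After composition with the flow, the parabolic maximum principle gives $0\le\theta\le e^{Ct}\norm{\rho_0}_\infty$, uniformly in $n$. A weak limit as $n\to\infty$ is a bounded solution of \eqref{eq:cont}, so it equals $\rho$. Hence $\rho\ge0$.

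In general we may assume, by stopping, that $\int_0^\infty\norm u_p^q\,dt\le R$. Put $u_\eps=\one_{\norm u_p\le1/\eps}\,e^{-\eps\Box}u$. Then $\norm{u_\eps}_p\le C\norm u_p$, and $u_\eps\to u$ in $L^q(\Omega\times\R_+;L^p)$. The corresponding solutions $\rho_\eps$ are nonnegative and satisfy \eqref{eq:mainest} uniformly. Any weak limit is a nonnegative global solution with velocity $u$, so it equals $\rho$. \qed

\subsection{Proof of Theorem \ref{thm:sys}}
(1) Choose compact convex sets $K_j$, $j\ge1$, exhausting $\cO$, with $K_j\subset\operatorname{int}K_{j+1}$ for all $j\ge0$. Let $\pi_j$ be the nearest-point projection onto $K_j$. Lemma \ref{lem:fix} gives a global solution $U_j$ for the flux $F(t,\pi_jU)$.

The $K_j$-valued functions form a weakly closed set. So the first time $\tau_j$ at which $U_j$ leaves this set is a stopping time, and $(U_j,\tau_j)$ is a local solution of \eqref{eq:sys}. Conversely, a $K_j$-valued local solution $(V,\tau)$ also solves the truncated equation. Hence $V=U_j$ on $[0,\tau]$ and $\tau\le\tau_j$. It follows that the $\tau_j$ increase, and that the $U_j$ define a solution $U$ on $[0,\tau_*)$, where $\tau_*=\lim\tau_j$. This solution has the stated uniqueness property.

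Set $\tau_0=0$. We claim that $\tau_{j+1}>\tau_j$ on $\{\tau_j<\infty\}$. Restart \eqref{eq:mild} for $U_{j+1}$ at time $\tau_j$. The first term stays in $K_j$. By \eqref{eq:stopped}, the second tends to zero in $L^\infty(M)$ as $t\downarrow\tau_j$, almost surely. Since $K_j\subset\operatorname{int}K_{j+1}$, the claim follows. In particular $\tau_*>0$.

For $j\ge1$, stopping $U_{j+1}$ when it leaves $K_j$ gives a $K_j$-valued local solution, so this exit occurs no later than $\tau_j$. On $\{\tau_*<\infty\}$ we have $\tau_j<\tau_{j+1}$ for all $j$. Thus $U$ leaves every $K_j$ before $\tau_*$.

(2) After the time change of Section \ref{sec:noise}, the flux has Lipschitz constant $\eta=\nu_0L/\nu$ on $K$. Let $U$ be the global solution for this flux composed with the projection onto $K$. Subtracting the divergence-free flux of the constant $\bar U_0$, we have
$$
U=S_tU_0+\Psi[\tilde F],\qquad\|\tilde F\|_p\le\eta\min\bigl(\|U-\bar U_0\|_\infty,\operatorname{diam}K\bigr).
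$$
By \eqref{eq:decay2} and \eqref{eq:stopped}, for every finite $T$,
$$
\EE\int_0^T\|\tilde F\|_p^q\,dt\le C\eta^q\Bigl(\|U_0-\bar U_0\|_\infty^q+\EE\int_0^T\|\tilde F\|_p^q\,dt\Bigr).
$$
If $\eta$ is small, we absorb the last term and let $T\to\infty$. Then \eqref{eq:max} gives
$$
\EE\sup_{t\ge0}\|\Psi[\tilde F]\|_\infty^q\le C\eta^q\|U_0-\bar U_0\|_\infty^q .
$$
Recall that $S_tU_0$ takes values in $K_0$. On the event that the supremum is at most $\delta$, the solution $U$ never leaves $K$, and so $\tau_*=\infty$. Markov's inequality finishes the proof. \qed

\subsection{Proofs of the corollaries}
For Corollary \ref{cor:euler}, take $\cO=(0,\infty)\times\R^d$. The flux is locally Lipschitz and independent of $(t,x)$. So \eqref{eq:flux} holds with constant $g_K$ for every $p$, and constant states have divergence-free flux. Since $\alpha<1/2$, condition \eqref{eq:LPS} holds for all large $p$ and $q$. Apply Theorem \ref{thm:sys}.

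For Corollary \ref{cor:agg}, choose $q$ large enough for \eqref{eq:LPS}. Minkowski's inequality gives $\norm u_p\le C\norm\rho_1$, so \eqref{eq:flux} holds with $\cO=\R$. Let $\rho$ be the maximal solution. Up to $\tau_j$ it solves \eqref{eq:cont} with the progressively measurable velocity $u\one_{[0,\tau_j]}$. By Theorem \ref{thm:main} it is nonnegative, and therefore $\norm u_p\le C\norm{\rho_0}_1$. Now \eqref{eq:mainest} bounds $\EE\sup_{t\le T\wedge\tau_j}\norm\rho_\infty^q$ uniformly in $j$. By Theorem \ref{thm:sys}(1), $\tau_*=\infty$ almost surely. \qed

\section{Concentration beyond the threshold, proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

The velocity will compress a small ball that follows the large scales of the noise. It does so faster than the small scales can disperse the mass. We work on a basis carrying the $B^i$, with $\nu=\nu_0$. It is enough to make the norm of $u$ as small as we like, which accounts for the time change.

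Fix $j\ge1$, a small scale $\ell=\ell_m$, and a time $T=\eps\ell^{2-2\alpha}$ with $\eps\le1$. Let $X$ solve $dX=\sum_{i\in I_m}\sigma_i(X)\circ dB^i$ from a fixed point. Let $0\le\zeta\le1$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. With $r=r(x,X_t)$ and $t\le T$, define
$$
u_j=-\frac j{2T}\,\one_{r\le\ell}\,\nabla_xr^2,\qquad\phi_j=\zeta\bigl(e^{2jt/T}r^2/\ell^2\bigr).
$$
For a frozen centre, $\partial_t\phi_j+u_j(\phi_j)=0$. Moreover,
\begin{equation}\label{eq:ends}
\ip1{\phi_j(0)}\ge c\,\ell^d,\qquad\norm{\phi_j(T)}_1\le Ce^{-jd}\ell^d,
\end{equation}
and
$$
\norm{u_j}_{L^1(0,T;L^1)}\le Cj\ell^{d+1},\qquad\norm{u_j}_{L^q(0,T;L^p)}\le Cj\,\eps^{1/q-1}\ell^{\,\omega_0}.
$$
Here $\omega_0=(2-2\alpha)/q+d/p-(1-2\alpha)$, which is positive by assumption.

Let $(\rho,\tau)$ be a local solution for some velocity $u$, with $\rho_0=1$ and $|\rho|\le R$. It\^o's product formula, extended from tensor products as in Section \ref{sec:linear}, gives
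\begin{align*}
d\ip\rho{\phi_j}={}&\ip\rho{(u-u_j)(\phi_j)}dt+\Bigl\langle\rho,\int_\ell^\infty\bL_{\ell'}\phi_j\,\mu(d\ell')+\Div_x(A_m\nabla_x\phi_j)\Bigr\rangle dt\\
&+\sum_{i\in I_m}\ip\rho{\hat\sigma_i\phi_j}dB^i+\sum_{i\notin I_m}\ip\rho{\sigma_i(\phi_j)}dB^i .
\end{align*}
The derivatives of $\phi_j$ are supported where $e^{-j}\ell/2\le r\le\ell$. By Lemma \ref{lem:two}(2) and \eqref{eq:tail}, the second drift is bounded by $C_jR\ell^{d+2\alpha-2}$. Likewise, the bracket of the martingale part grows at a rate of at most $C_jR^2\ell^{2d+2\alpha-2}$. Hence
\begin{equation}\label{eq:err}
\begin{split}
\EE\bigl|\ip\rho{\phi_j}(T\wedge\tau)-\ip1{\phi_j(0)}\bigr|\le{}&C_jR\sqrt\eps\,\ell^d\\
&+C_jR\,\ell^{-1}\,\EE\int_0^T\norm{u-u_j}_1\,dt ,
\end{split}
\end{equation}
where $C_j$ does not depend on $\ell$ or $\eps$.

Choose $\eps=\eps_j$ with $C_j\sqrt{\eps_j}\le1/j$. Then choose the scales $\ell=\ell^{(j)}$ inductively, write $T_j$ for the corresponding times, and set $u=\sum_ju_j\one_{(T_{j+1},T_j]}$. On $[0,T_j]$, the fields $u$ and $u_j$ differ only before $T_{j+1}$. Hence
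$$
\int_0^{T_j}\norm{u-u_j}_1\,dt\le Cj(\ell^{(j)})^{d+1}\frac{T_{j+1}}{T_j}+C\sum_{i>j}i\,(\ell^{(i)})^{d+1}.
$$
If the scales decrease fast enough, then $T_j\downarrow0$, the norm $\norm u_{L^q_tL^p_x}$ is as small as we wish, and the last term of \eqref{eq:err} is at most $R(\ell^{(j)})^d/j$. None of these choices depends on $\rho$ or $R$.

Now \eqref{eq:ends} and \eqref{eq:err} give
$$
\bigl(c-CRe^{-jd}\bigr)\,\P(\tau\ge T_j)\le2R/j .
$$
Letting $j\to\infty$, we obtain $\P(\tau>0)=0$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:scale}}
The operator $\delta d$ vanishes on exact and harmonic forms, and it equals $\Box$ on coexact forms. So $Q_\ell$ is the kernel of $c_d^2\ell^{d+2}\,\delta d\,e^{-\ell^2\Box}$. Its operator norm on $L^2$ is at most $c_d^2\ell^d$, which is (3). For $\ell\ge1$, the bounds in (1) and (4) follow from the spectral gap and the polynomial growth of $\norm{e_k}_{C^l}$ in $\lambda_k$.

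For $\ell\le1$, apply $\delta d$ in the variable $x$ to \eqref{eq:heat}, with $t=\ell^2$. Each derivative of the Gaussian factor costs at most $C/\ell$. The sum in (1) is a trace of $\nabla_x^l\nabla_y^lQ_\ell$ on the diagonal, so (1) follows. Off the diagonal the Gaussian and its derivatives are $O(\ell^L)$ for every $L$.

In normal coordinates dilated by $1/\ell$, the metric, the function $r^2/\ell^2$ and the kernel $\Phi_0$ converge smoothly to their Euclidean counterparts. The Euclidean operator $\delta d$ is $\nabla\Div-\Delta$. This proves (4).

On the diagonal, $r^2$ and its first derivatives vanish. The only term of order $\ell^0$ in $Q_\ell(x,x)$ comes from putting both derivatives on $r^2$ in the term $j=0$. It equals $Q_*(0)=2I$ in an orthonormal frame. Every other term is a smooth tensor field multiplied by a positive power of $\ell^2$, or part of the remainder in \eqref{eq:heat}. This proves (2). \qed

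\subsection{Commutator estimates}

\begin{lemma}[commutators]\label{lem:comm}
Let $0<\ell\le1$, $\Lambda=1-\ell^2\Delta$, $K\in\mathbb Z$, and $\norm g_{(K)}=\|\Lambda^{K/2}g\|_2$. For $\ell'\ge\ell$,
$$
\Bigl|\sum_k\ip{[b_{\ell',k},[b_{\ell',k},\Lambda^K]]g}g\Bigr|\le C_K\,\ell'^{-2}\norm g_{(K)}^2 .
$$
If a symmetric tensor $E$ satisfies $\norm E_{C^l}\le C_l\,\ell^2$ for all $l$, then
$$
|\ip{\Lambda^Kg}{\Div(E\nabla g)}|\le C_K\norm g_{(K+1)}^2 .
$$
\end{lemma}

\begin{proof}
Call an operator \emph{admissible} if, in a fixed finite atlas, it has the form $\sum_{|\beta|\le2}c_\beta(x)(\ell\partial)^\beta$, with each derivative $(\ell\partial)^{\beta'}c_\beta$ bounded uniformly in $\ell$ and $\ell'$. The coefficients may be scalars, or square-summable sequences indexed by $k$.

For $K\ge0$, elliptic regularity shows that $\norm g_{(K)}$ is equivalent to $\sum_{|\beta|\le K}\|(\ell\partial)^\beta g\|_2$, uniformly in $\ell$. By the Leibniz rule, duality and interpolation, an admissible operator and its adjoint are bounded from $\norm\cdot_{(K+2)}$ to $\norm\cdot_{(K)}$ for every $K\in\mathbb Z$. The operator $\Div(E\nabla\,\cdot\,)$ is admissible, which gives the second claim.

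Write $b_k=b_{\ell',k}$ and $P_k=[b_k,\Lambda]$. Each $P_k$ is symmetric. In a chart, the third-order terms of the commutator cancel, so schematically
$$
P_k=(b_k,\partial b_k)\cdot(\ell\partial)^2+\ell\,(b_k,\partial b_k,\partial^2b_k)\cdot(\ell\partial),
$$
with smooth factors coming from the metric. Commuting once more with $b_k$ again preserves the order and adds one derivative to the coefficients. By Lemma \ref{lem:scale}(1) and $\ell\le\ell'$, both the sequence-valued operator $\ell'(P_k)_k$ and the scalar operator $\ell'^2\sum_k[b_k,P_k]$ are admissible.

Now use the Leibniz rule for commutators and the identity $[b_k,\Lambda^{-1}]=-\Lambda^{-1}P_k\Lambda^{-1}$. They express $\sum_k[b_k,[b_k,\Lambda^K]]$ as a finite combination of the operators
\begin{align*}
&\Lambda^{j_1}\Bigl(\sum_k[b_k,P_k]\Bigr)\Lambda^{j_2},&&j_1+j_2=K-1,\\
&\sum_k\Lambda^{j_1}P_k\Lambda^{j_2}P_k\Lambda^{j_3},&&j_1+j_2+j_3=K-2 .
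\end{align*}
Each of these maps $\norm\cdot_{(K)}$ to $\norm\cdot_{(-K)}$ with norm at most $C_K\ell'^{-2}$. This proves the first claim.
\end{proof}

\end{document}
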